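\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\POL}{P^c_{\mathcal{F}}(E,r)}

\title{On the cardinality constrained delta-matroid polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A cardinality constraint admits only those solutions of a combinatorial optimization problem whose size lies in a prescribed set. Maurras and Stephan showed that such a constraint is easy to handle on a matroid. We study constraints in which every element is counted with an integer multiplicity, given in unary. The classical algebraic algorithms then find a feasible solution, but they find a cheapest one only if the costs are unary as well. We remove this restriction for all linear delta-matroids: optimization with arbitrary binary costs, and separation over the associated polytope, can be done in randomized polynomial time. The same holds for exact matching in general graphs with binary costs on the vertices, or on the edges at logarithmically many vertices. As consequences we obtain fully polynomial randomized approximation schemes that never exceed the budget for the budgeted delta-matroid and vertex cost problems, and a polynomial time count of the optimal solutions in the regular case. All results come from one theorem, which finds a cheapest set on which a given linear combination of Pfaffians does not vanish.
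\end{abstract}

\section{Introduction}

Let $E$ and $T$ be disjoint finite sets, and let $A$ be an \emph{alternating} matrix, that is, a skew-symmetric matrix with zero diagonal, indexed by $T\cup E$. Its entries are rational or lie in a finite field. We write $A[X]$ for the principal submatrix on $X$ and put
\[
\cF:=\{X\subseteq E : A[T\cup X]\mbox{ is nonsingular}\}.
\]
The nonempty set systems of this form are the \emph{linear delta-matroids} (see Bouchet~\cite{Bouchet} and, for this way of representing them, Koana and Wahlstr\"om~\cite{KW}). If $N$ is a $T\times E$ matrix of full row rank and $A=\left(\begin{smallmatrix}0&N\\-N^{\top}&0\end{smallmatrix}\right)$, then $\cF$ is the basis system of the matroid represented by $N$. Another example is the family of vertex sets of the matchings in a graph.

Given \emph{multiplicities} $r\in\Z^E$ and a finite set $c$ of integers, the \emph{cardinality constrained delta-matroid polytope} is
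\[
\POL:=\operatorname{conv}\{\chi^X : X\in\cF,\ r(X)\in c\},
\]
where $r(X):=\sum_{e\in X}r_e$. We set $R:=\sum_{e}|r_e|$. A fixed number of such constraints can be merged into one by treating them as the digits of a number, and this increases $R$ only polynomially. Projections of $\cF$, such as the independent sets of a linear matroid, are included by giving the hidden elements multiplicity and cost zero.

For the independent sets of a matroid and $r\equiv1$, Maurras and Stephan~\cite{MS} found a complete linear description and a polynomial separation routine. Their work was extended to polymatroids in \cite{MSS} and to dual consistent systems by Fujishige and Ma{\ss}berg~\cite{FM}. Gabow and Tarjan~\cite{GT} treated matroid bases with $r\in\{0,1\}^E$. In these cases the least cost of a solution with $r(X)=k$ is a convex function of $k$.

Larger multiplicities destroy this convexity. Take a path with three edges and double each edge. Give one edge of each pair multiplicity and cost $0$, and give the other three edges multiplicities $1,1,3$ and costs $1,1,0$. The cheapest spanning trees with $r(X)=0,1,2,3$ then cost $0,1,2,0$.

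For general $r$, Barahona and Pulleyblank~\cite{BP}, Mulmuley, Vazirani, and Vazirani~\cite{MVV}, and Camerini, Galbiati, and Maffioli~\cite{CGM} decide feasibility by reading off a coefficient of a determinant or a Pfaffian. Costs enter this method as exponents of a second variable, so the running time grows with their magnitude. The algorithm of Eisenbrand, Rohwedder, and W\k{e}grzycki~\cite{ERW} works for all matroids, but it is exponential in the largest multiplicity.

The same gap appears in approximation. For the constrained spanning tree problem, the schemes that respect the budget are exponential in $1/\varepsilon$ (Ravi and Goemans~\cite{RG}, Hassin and Levin~\cite{HL}, and, for all matroids, Doron-Arad, Shachnai, and Shmerler~\cite{DSS}). The fully polynomial scheme of Hong, Chung, and Park~\cite{HCP} may exceed the budget.

Throughout, a \emph{randomized algorithm} may err with a prescribed probability $\delta$, and its running time also depends polynomially on $\log(1/\delta)$. Our main results are the following two theorems.

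\begin{Theorem}\label{T:main}
Given $A$, $r$, $c$, and costs $w\in\Z^E$ in binary, a randomized algorithm solves
\[
\min\{w(X) : X\in\cF,\ r(X)\in c\}
\]
in time polynomial in $R$ and the input length.
\end{Theorem}

\begin{Theorem}\label{T:matching}
Let $G=(V,F)$ be any graph, $T\subseteq V$, $r\in\Z^F$, and let $w\in\Z^V$ be given in binary. Among the matchings $M$ that cover $T$ and satisfy $r(M)\in c$, a randomized algorithm finds one whose set of covered vertices is cheapest, in time polynomial in $R$ and the input length.
\end{Theorem}

Both hypotheses of Theorem~\ref{T:main} are needed. With binary $r$ the problem contains {\sc Subset Sum}. For a matroid given by an oracle, even feasibility requires superpolynomially many queries, as shown by Doron-Arad, Kulik, and Shachnai~\cite{DKS}. Theorem~\ref{T:matching} contains {\sc Exact Matching} in general graphs, for which no deterministic polynomial algorithm is known (see Goel~\cite{Goel}).

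The proof reads the costs bit by bit, as in the scaling method of Edmonds and Karp~\cite{EK}. We have no dual solution to carry from one phase to the next. Instead we carry the generating function of the nearly optimal solutions. At every scale this function is a limit of sums of polynomially many Pfaffians. We show that such a limit can be stored in a linear sketch of polynomial size, and that a fresh sketch can be computed from an old one.

Several ideas are borrowed from complexity theory. Rebuilding a representation after every step, so that its size does not accumulate, goes back to Impagliazzo and Wigderson~\cite{IW}. Lower bound arguments were turned into learning algorithms in \cite{CIKK,GKS}. Rank methods for sums of Pfaffians (fermionic Gaussian states) appear in \cite{WWLL,RS}. Blocks of unequal sizes in rank arguments are used by Limaye, Srinivasan, and Tavenas~\cite{LST}, and index sets with bounded product by Forbes, Ghosh, and Saxena~\cite{FGS}. We use none of these results directly.

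Section~2 contains the proofs. After two rank bounds we construct the sketch and solve the optimization problem. We then turn to matchings, budgets, counting, and separation. Section~3 says what remains open.

\section{Algorithmic analysis of $\POL$}

We recall three standard identities (see \cite{Knuth,Stembridge}). The empty Pfaffian is $1$, and Pfaffians of odd order are $0$. For alternating matrices $A,B$ on $S=\{1,\dots,s\}$,
\begin{equation}\label{eq:sum}
\Pf(A+B)=\sum_{K\subseteq S}\sigma(K)\Pf A[K]\,\Pf B[S\setminus K],
\end{equation}
where $\sigma(K)$ is the sign of the shuffle that moves $K$ to the front. If $A$ is nonsingular, then
\begin{align}
\Pf A[S\setminus X]&=(-1)^{\sum_{x\in X}x}\,\Pf A\cdot\Pf (A^{-1})[X],\label{eq:jacobi}\\
\Pf\begin{pmatrix}A&N\\-N^\top&C\end{pmatrix}&=\Pf A\cdot\Pf(C+N^\top A^{-1}N).\label{eq:schur}
\end{align}

Let $\K$ be a finite field with algebraic closure $\bar\K$, and let $E=\{1,\dots,n\}$ with $n\ge2$. The even part $\Lambda$ of the exterior algebra of $\bar\K^E$ is commutative. It has the basis $e_X=e_{x_1}\wedge\dots\wedge e_{x_d}$, where $X=\{x_1<\dots<x_d\}$ and $d$ is even. A \emph{functional} is a linear map $\psi:\Lambda\to\bar\K$. We write $\psi(X):=\psi(e_X)$ and call $\{X:\psi(X)\neq0\}$ the \emph{support} of $\psi$. All functionals handled by our algorithms have their values $\psi(X)$ in $\K$.

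An alternating bilinear form $\omega$ defines the functional
\[
G_\omega(v_1\wedge\dots\wedge v_d):=\Pf\Omega,\qquad \Omega:=(\omega(v_i,v_j))_{i,j}.
\]
By \eqref{eq:sum}, for all scalars $\kappa_i$ we have
\begin{equation}\label{eq:eval}
G_\omega\Big(\prod_{i=1}^{d/2}(\kappa_i+v_{2i-1}\wedge v_{2i})\Big)
=\Pf\Big(\Omega+\bigoplus_{i=1}^{d/2}\left(\begin{smallmatrix}0&\kappa_i\\-\kappa_i&0\end{smallmatrix}\right)\Big).
\end{equation}
Let $\cS_m$ be the Zariski closure of the set of all sums $\alpha_1G_{\omega_1}+\dots+\alpha_mG_{\omega_m}$. It is closed under scalar multiples, and $\cS_m+\cS_{m'}\subseteq\cS_{m+m'}$.

\begin{Lemma}\label{L:closure}
\begin{enumerate}
\item[(a)] If $\psi\in\cS_m$ and $L:\bar\K^{E'}\to\bar\K^E$ is linear, then the pull-back $L^*\psi$ is in $\cS_m$.
\item[(b)] If $\psi\in\cS_m$, then $\eta\mapsto\psi((\kappa+x\wedge y)\eta)$ is in $\cS_m$ for every scalar $\kappa$ and all vectors $x,y$.
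\item[(c)] If a polynomial $\phi(t)=\sum_{h\ge0}t^h\phi_h$ lies in $\cS_m$ for all $t\neq0$, then $\phi_s\in\cS_{(s+1)m}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) holds because $L^*G_\omega=G_{L^*\omega}$.

(b) First, let $\kappa\neq0$. The forms $\omega$ with $\gamma:=\kappa+\omega(x,y)\neq0$ are dense. For these forms, \eqref{eq:eval} and \eqref{eq:schur} show that the operation maps $G_\omega$ to $\gamma G_{\omega'}$, where
\[
\omega'(v,v')=\omega(v,v')-\gamma^{-1}\big(\omega(x,v)\omega(y,v')-\omega(x,v')\omega(y,v)\big).
\]
The operation is linear, so it preserves $\cS_m$. The case $\kappa=0$ follows since $\cS_m$ is closed.

(c) Take distinct nonzero $\lambda_0,\dots,\lambda_s$. Choose $\beta_j$ such that $\sum_j\beta_j\lambda_j^h$ is $0$ for $0\le h<s$ and $1$ for $h=s$. Then $t^{-s}\sum_j\beta_j\phi(\lambda_jt)$ is a polynomial in $t$. It lies in $\cS_{(s+1)m}$ for $t\neq0$ and equals $\phi_s$ at $t=0$.
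\end{proof}

The bound in (c) does not depend on the degree of $\phi$, which will be exponentially large.

For an alternating matrix $Y$ on $E$ we put
\[
e^Y:=\prod_{a<b}(1+Y_{ab}\,e_a\wedge e_b)=\sum_X\Pf Y[X]\,e_X,
\qquad \psi_Y(\eta):=\psi(e^Y\eta).
\]
Then $e^Ye^{Y'}=e^{Y+Y'}$. Moreover, $1+x\wedge y=e^{Y}$ for $Y=xy^\top-yx^\top$, because this matrix has rank at most two. By Lemma~\ref{L:closure}(b), $\psi\in\cS_m$ implies $\psi_Y\in\cS_m$. The polynomials $\Pf Y[X]$ with $|X|$ even are linearly independent. Hence $\psi_Y(1)$ is a nonzero polynomial in $Y$, of degree at most $n/2$, whenever $\psi\neq0$.

Given $m\ge1$, let $q$ be the least even integer with $2^q>m$, and set
\[
D:=40q-2,\qquad \Pi:=n^5m^{48}2^{50D}.
\]
Since $2^q\le4m$, both $2^D$ and $\Pi$ are polynomial in $m$ and $n$. Logarithms are binary, and ``random'' means uniformly distributed over $\K$.

\subsection{Two rank bounds}

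If a matrix depends linearly on $\psi$ and has rank at most $\rho$ for every $G_\omega$, then it has rank at most $m\rho$ on $\cS_m$. We use this for two families of matrices.

\begin{Lemma}\label{L:rank1}
Let $\psi\in\cS_m$, let $v_1,\dots,v_{40q}$ be vectors, and put $S_1=\{1,\dots,34q\}$ and $S_2=\{34q+1,\dots,40q\}$. Write $v_X$ for the ordered wedge product of the $v_i$ with $i\in X$. Let $H=(\psi(v_{P\cup Q}))_{P,Q}$, where $P$ runs over the even subsets of $S_1$ with $|S_1\setminus P|\le q$ and $Q$ runs over all even subsets of $S_2$. Then the rows of $H$ are linearly dependent, and so are its columns.
\end{Lemma}

\begin{proof}
Consider the matrix $(\Pf\Omega[P\cup Q])_{P,Q}$ for an alternating matrix $\Omega$ of order $40q$. To bound its rank we may assume, by density, that $\Omega$ is nonsingular. Put $B=\Omega^{-1}$, $X_1=S_1\setminus P$, and $X_2=S_2\setminus Q$. By \eqref{eq:jacobi}, the matrix equals $(\Pf B[X_1\cup X_2])$ up to a scaling of rows and columns.

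Write $B=B'+B''$, where $B''$ consists of the $S_2\times S_2$ block. By \eqref{eq:sum},
\[
\Pf B[X_1\cup X_2]=\sum_{J\subseteq X_2}\pm\Pf B'[X_1\cup J]\,\Pf B''[X_2\setminus J],
\]
and the sign depends only on $J$ and $X_2$. The first factor vanishes if $|J|>|X_1|$, and $|X_1|\le q$. Each $J\subseteq S_2$ contributes a matrix of rank at most one. Thus the rank is at most $\sum_{j\le q}\binom{6q}{j}\le(6\mathrm e)^q<17^q$.

It follows that $H$ has rank at most $m17^q<34^q$. It has at least $\binom{34q}{q}\ge34^q$ rows. Since $q\ge2$, it has $2^{6q-1}\ge34^q$ columns.
\end{proof}

\begin{Lemma}\label{L:rank2}
Let $d\le D$ be even, and let $a\in\{1,\dots,n\}^d$ satisfy $\prod_ia_i>\Pi$. In polynomial time one can find a partition $\{1,\dots,d\}=I\,\dot\cup\,J$ and sets $B_i$ with $a_i\in B_i\subseteq\{1,\dots,a_i\}$ such that the following holds. For every $\psi\in\cS_m$ and all vectors $u_{i,b}$, the matrix $H$ with entries
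\[
\psi(u_{1,b_1}\wedge\dots\wedge u_{d,b_d}),\qquad b_i\in B_i,
\]
with rows indexed by $(b_i)_{i\in I}$ and columns indexed by $(b_j)_{j\in J}$, has dependent rows and dependent columns.
\end{Lemma}

\begin{proof}
All sizes $|B_i|$ will be powers of two. For an integer $\theta\ge1$, let $N_I(\theta)$ and $N_J(\theta)$ be the numbers of positions in $I$ and in $J$ with $|B_i|\ge2^\theta$. Then $H$ has $2^{\sum_\theta N_I(\theta)}$ rows and $2^{\sum_\theta N_J(\theta)}$ columns. Put
\[
\mu:=\sum_{\theta\ge1}\min\{N_I(\theta),N_J(\theta)\}.
\]

(1) \emph{The rank of $H$ is at most $m2^{d+\mu}$.} It suffices to prove the bound $2^{d+\mu}$ for $\psi=G_\omega$. In each pair of positions, call the one with the larger set $B_i$ the \emph{leader}, breaking ties by index. Split the matrix $(\omega(u_{i,b_i},u_{j,b_j}))_{i,j}$ as $\Omega_I+\Omega_J$, according to whether the leader of $\{i,j\}$ is in $I$ or in $J$. By \eqref{eq:sum}, $H$ is a signed sum of $2^d$ matrices $H_K$ with entries $\Pf\Omega_I[K]\,\Pf\Omega_J[\bar K]$, where $\bar K$ is the complement of $K$.

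Fix $K$ and let $P:=(K\cap J)\cup(\bar K\cap I)$. Once the indices $b_p$ with $p\in P$ are prescribed, the first Pfaffian depends only on the row and the second only on the column. Hence $H_K$ is tiled by $\prod_{p\in P}|B_p|$ submatrices of rank at most one.

Suppose that $H_K\neq0$. Then $K$ splits into pairs with leaders in $I$, and $\bar K$ splits into pairs with leaders in $J$. So each $p\in P$ is the non-leader of a pair with one position in $I$ and one in $J$. These pairs are disjoint. If $|B_p|\ge2^\theta$, then the same is true of the leader. Therefore at most $\min\{N_I(\theta),N_J(\theta)\}$ positions $p\in P$ have $|B_p|\ge2^\theta$. This gives $\prod_{p\in P}|B_p|\le2^\mu$ and proves (1).

(2) \emph{Choice of the sets.} We let $I$ and $J$ take turns at being the larger side. Let $h_i$ be the largest even integer with $2^{h_i}\le a_i$, and let $N(\theta):=|\{i:h_i\ge\theta\}|$. For $l\ge0$ put
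\[
\Theta_l:=\{\theta\ge1 : 6\cdot4^l\le N(\theta)<24\cdot4^l\}.
\]
This is an interval of even length, because $N$ is nonincreasing and $N(2s-1)=N(2s)$. We prescribe
\[
(N_I(\theta),N_J(\theta)):=
\begin{cases}
(0,0)&\mbox{if }N(\theta)<6,\\
(2\cdot4^l,\ 4^l)&\mbox{on the upper half of }\Theta_l,\\
(2\cdot4^l,\ 4\cdot4^l)&\mbox{on the lower half of }\Theta_l.
\end{cases}
\]
Both functions are nonincreasing in $\theta$, and their sum is at most $N(\theta)$. Hence they can be realized as follows. Run through the values of $\theta$ in decreasing order. At each value, add unused positions with $h_i\ge\theta$ to $I$ and $J$ until the prescribed numbers are reached, and give them sets of size $2^\theta$. At the end, put each remaining position into $I$ with $B_i=\{a_i\}$.

(3) \emph{Comparison.} Let $g:=\frac12\sum_l4^l|\Theta_l|$. Then $H$ has $2^{\mu+g}$ rows and $2^{\mu+2g}$ columns. Since $a_i/4<2^{h_i}\le n$,
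\[
\log\Pi-2D<\sum_ih_i=\sum_{\theta\ge1}N(\theta)\le5\log n+48g.
\]
By the choice of $\Pi$, this yields $2^g>m2^D$. The claim now follows from (1).
\end{proof}

\subsection{A linear sketch}

The rank bounds let us compute one entry of a matrix from the others. Move the wanted entry $z$ to the lower right corner, so that
\[
H=\begin{pmatrix}H'&x\\y^\top&z\end{pmatrix}.
\]
The \emph{corner rule} solves $\lambda^\top H'=y^\top$ and returns $\lambda^\top x$. If there is no solution, it returns $0$.

\begin{Lemma}\label{L:corner}
Let $H$ have at most $N$ entries, each a polynomial over $\K$ of degree at most $\Delta$ in variables $\xi$, and let $\rho$ be its rank over $\bar\K(\xi)$. Suppose that at some point over $\bar\K$ the rank is $\rho$ and the last row is a combination of the other rows. Suppose the same for the last column, possibly at another point. Then the corner rule is correct at a random $\xi$ with probability at least $1-N\Delta/|\K|$.
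\end{Lemma}

\begin{proof}
By hypothesis, the rank over $\bar\K(\xi)$ remains $\rho$ when the last row is deleted, and also when the last column is deleted. So over this field the last row and the last column are combinations of the others, and $H'$ has rank $\rho$. By the Schwartz--Zippel lemma, a fixed nonzero $\rho\times\rho$ minor of $H'$ is nonzero at $\xi$ with the stated probability.

At such a point $H$ and $H'$ have the same rank. Hence $\lambda$ exists, and there is a vector $\nu$ with $x=H'\nu$ and $z=y^\top\nu$. Thus $\lambda^\top x=y^\top\nu=z$.
\end{proof}

We say that an event is \emph{likely} if it fails with probability at most $\operatorname{poly}(m,n)/|\K|$. Running times in this subsection count operations in $\K$. The next lemma reduces the degree.

\begin{Lemma}\label{L:degree}
Fix $\psi\in\cS_m$ and $v_1,\dots,v_{D+2}\in\K^E$, and let $Y$ be random. A polynomial time procedure, which is likely to be correct, computes $\psi_Y(v_1\wedge\dots\wedge v_{D+2})$ from the values $\psi_Y(v_X)$ with $|X|\le D$.
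\end{Lemma}

\begin{proof}
Let $H(Y)$ be the matrix of Lemma~\ref{L:rank1} for $\psi_Y$. The wanted value is its entry $(S_1,S_2)$, and all other entries are given. We check the hypothesis of Lemma~\ref{L:corner}.

Let $L:\bar\K^{S_1}\to\bar\K^E$ map $e_i$ to $v_i$, and extend $L$ to the exterior algebras. The row indices $e_P$ span an ideal $\mathcal J$ in the even exterior algebra of $\bar\K^{S_1}$. Choose $Y$ over $\bar\K$ such that $H(Y)$ has maximum rank. By Lemma~\ref{L:rank1}, there is a nonzero $\lambda=\sum_P\lambda_Pe_P\in\mathcal J$ with $\psi_Y(L(\lambda)v_Q)=0$ for all $Q$.

For an alternating matrix $Z$ on $S_1$, the coefficient of $e_{S_1}$ in $e^Z\lambda$ is $\sum_P\pm\lambda_P\Pf Z[S_1\setminus P]$. This is a nonzero polynomial in $Z$, so we can fix a $Z$ at which it does not vanish. Since $L(e^Z)$ is a product of factors $1+x\wedge y$, it equals $e^{Z'}$ for some $Z'$. Consequently,
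\[
\psi_{Y-Z'}\big(L(e^Z\eta)\,v_Q\big)=\psi_Y\big(L(\eta)\,v_Q\big)\qquad\mbox{for all }\eta\in\mathcal J\mbox{ and all }Q.
\]
Multiplication by $e^Z$ is invertible on $\mathcal J$, so $H(Y-Z')$ has the same rank as $H(Y)$. Its rows satisfy the dependency $e^Z\lambda$, which involves the row $S_1$.

The argument for the columns is the same, with the whole even exterior algebra of $\bar\K^{S_2}$ in place of $\mathcal J$.
\end{proof}

There are still about $n^D$ values $\psi_Y(X)$ with $|X|\le D$, which is too many to store. A \emph{frame} is a family $u$ of vectors $u_{i,a}\in\K^E$, where $1\le i\le D$ and $1\le a\le n$. The \emph{sketch} of $\psi$ at $(Y,u)$ is the list of the values
\[
\psi_Y(u_{1,a_1}\wedge\dots\wedge u_{d,a_d}),\qquad d\le D\mbox{ even},\quad a_1\cdots a_d\le\Pi.
\]
It depends linearly on $\psi$, and its entry for $d=0$ is $\psi_Y(1)$. Its size is polynomial, because for every $x\ge1$,
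\begin{equation}\label{eq:count}
\big|\{a\in\Z_{\ge1}^d : a_1\cdots a_d\le x\}\big|\le\sum_{a}\Big(\frac{x}{a_1\cdots a_d}\Big)^2\le2^dx^2.
\end{equation}

\begin{Lemma}\label{L:decode}
Fix $\psi\in\cS_m$, a matrix $Y$, and $v_1,\dots,v_d\in\K^E$ with $d\le D$ even. Let $u$ be a random frame. A polynomial time procedure, which is likely to be correct, computes $\psi_Y(v_1\wedge\dots\wedge v_d)$ from the sketch of $\psi$ at $(Y,u)$.
\end{Lemma}

\begin{proof}
It is likely that $u_{i,1},\dots,u_{i,n}$ is a basis for every $i$. For $j=0,\dots,d$ we compute the values
\[
\Phi_j(a_{j+1},\dots,a_d):=\psi_Y(v_1\wedge\dots\wedge v_j\wedge u_{j+1,a_{j+1}}\wedge\dots\wedge u_{d,a_d})
\]
for all index tuples with product at most $\Pi$. For $j=0$ they are given, and $\Phi_d$ is the answer.

To pass from $j$ to $j+1$, we first extend $\Phi_j$ to all tuples with product at most $n\Pi$, in order of increasing product. By \eqref{eq:count} there are polynomially many of them. For a new tuple, put $a_i=1$ and use $v_i$ as the only vector at each position $i\le j$. Form the matrix $H$ of Lemma~\ref{L:rank2} for $\psi_Y$. It has at most $n\Pi$ entries, and one of them is the new value. The others belong to tuples with smaller product and are known.

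We apply Lemma~\ref{L:corner}, with the coordinates of the vectors $u_{i,b}$, $i>j$, as variables. At a point of maximum rank, some row $(b_i)_{i\in I}$ is a combination of the others. Interchange $u_{i,b_i}$ and $u_{i,a_i}$ for every $i\in I$. This changes nothing at the positions $i\le j$. It permutes the rows and moves the dependent row to the place of the wanted one. The columns are treated in the same way. Thus the corner rule is likely to give the new value.

Finally, write $v_{j+1}=\sum_b\beta_bu_{j+1,b}$. Then
\[
\Phi_{j+1}(a_{j+2},\dots,a_d)=\sum_{b=1}^n\beta_b\,\Phi_j(b,a_{j+2},\dots,a_d),
\]
and all tuples on the right have product at most $n\Pi$. A union bound over all uses of the corner rule completes the proof.
\end{proof}

\begin{Theorem}\label{T:resample}
Fix $\psi\in\cS_m$, and let $Y,u,Y',u'$ be random and independent. A polynomial time randomized procedure, which is likely to be correct, computes the sketch of $\psi$ at $(Y',u')$ from its sketch at $(Y,u)$.
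\end{Theorem}

\begin{proof}
Let $p=\binom n2$. Replace the entries of $Y$ by those of $Y'$, one pair $a<b$ at a time. This gives matrices $Y=Y_0,Y_1,\dots,Y_p=Y'$, each uniformly distributed. Let $u^0=u$ and $u^p=u'$, and draw fresh frames $u^1,\dots,u^{p-1}$. We compute the sketches at $(Y_i,u^i)$ in turn.

Suppose that step $i+1$ adds $\lambda$ to the entry $(a,b)$. Then
\[
\psi_{Y_{i+1}}(\eta)=\psi_{Y_i}(\eta)+\lambda\,\psi_{Y_i}(e_a\wedge e_b\wedge\eta).
\]
We need this for polynomially many products $\eta$ of at most $D$ vectors from $u^{i+1}$. If $e_a\wedge e_b\wedge\eta$ has $D+2$ factors, Lemma~\ref{L:degree} reduces its value to at most $2^{D+2}$ values on shorter products. That lemma applies because $Y_i$ is independent of $u^{i+1}$. All values on products of at most $D$ vectors are obtained from Lemma~\ref{L:decode}, which applies because $u^i$ is independent of $(Y_i,u^{i+1})$.

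The failure event of each call refers to its true input values. So a union bound over the polynomially many calls proves the claim.
\end{proof}

\subsection{Optimization problem}

\begin{Theorem}\label{T:sums}
Let $A_1,\dots,A_m$ be alternating matrices on $T\cup E$ over a finite field, with $T$ ordered before $E$. Let $\alpha_1,\dots,\alpha_m$ be scalars, let $w\in\Z^E$, and put
\[
\psi(X):=\sum_{j=1}^m\alpha_j\Pf A_j[T\cup X],\qquad X\subseteq E.
\]
A randomized algorithm does the following in time polynomial in the input length.
\begin{enumerate}
\item[(a)] It finds a set $X$ of minimum cost with $\psi(X)\neq0$, or reports that there is none.
\item[(b)] If $|T|$ is even and an alternating matrix $Z$ on $E$ is given, it computes the sum of $\psi(X)\Pf Z[X]$ over all such sets of minimum cost.
\end{enumerate}
\end{Theorem}

\begin{proof}
If $|T|$ is odd, add a new element to $T$ and a new element of cost zero to $E$. In every $A_j$, join the two by an entry $1$ and give them no other nonzero entries. So we may assume that $|T|$ is even, and then $\psi$ is a functional. Adding zero rows and columns if necessary, we may also assume $n\ge2$. We work in an extension $\K$ of the given field, whose size is fixed at the end.

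(1) \emph{Start.} We have $\psi(\eta)=\sum_j\alpha_jG_{A_j}(e_T\eta)$, so $\psi\in\cS_m$ by Lemma~\ref{L:closure}(a),(b). Formula \eqref{eq:eval} gives every entry of a sketch of $\psi$ in polynomial time. Its entry $\psi_Y(1)$ tests whether $\psi=0$. Assume from now on that $\psi\neq0$.

(2) \emph{The invariant.} Choose $\ell\ge1$ minimal with $|w_e|<2^\ell$ for all $e$. For $l=0,\dots,\ell$, let $w^l$ be $w/2^{\ell-l}$ with each entry rounded toward zero. Let $\opt_l$ be the minimum of $w^l$ on the support of $\psi$. For $s=0,\dots,n$ define
\[
\psi^{l,s}(X):=\begin{cases}\psi(X)&\mbox{if }w^l(X)=\opt_l+s,\\0&\mbox{otherwise.}\end{cases}
\]
The functional $X\mapsto t^{w^l(X)-\opt_l}\psi(X)$ is a polynomial in $t$. For $t\neq0$ it is a multiple of the pull-back of $\psi$ by a diagonal map. Lemma~\ref{L:closure}(a),(c) therefore gives
\[
\psi^{l,s}\in\cS_{(n+1)m}\qquad\mbox{for all $l$ and $s$.}
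\]
All sketches are taken with the parameter $(n+1)m$ in place of $m$. In phase $l$ we hold the sketches of $\psi^{l,0},\dots,\psi^{l,n}$ at a common random pair $(Y,u)$. For $l=0$ they come from (1), since $w^0=0$.

(3) \emph{One phase.} Let $b:=w^{l+1}-2w^l\in\{0,\pm1\}^E$, and let $\beta$ be the number of its entries $-1$. For $X$ in the support, put $s(X):=w^l(X)-\opt_l$ and $h(X):=2s(X)+b(X)+\beta$. Then
\begin{equation}\label{eq:slack}
w^{l+1}(X)=2\opt_l-\beta+h(X),\qquad 2s(X)\le h(X)\le2s(X)+n.
\end{equation}
For $\tau\neq0$ let $L_\tau$ be the diagonal matrix with entries $\tau^{b_e}$. Define functionals $\phi_h$ by
\begin{equation}\label{eq:phase}
\sum_{s=0}^n\tau^{2s+\beta}L_\tau^*\psi^{l,s}=\sum_{h=0}^{3n}\tau^h\phi_h.
\end{equation}
By \eqref{eq:slack}, $h(X)\le2n$ implies $s(X)\le n$. So for $h\le2n$, the functional $\phi_h$ is the restriction of $\psi$ to the family of \emph{all} sets with $h(X)=h$. The minimum $h_0$ of $h(X)$ is at most $n$, as any set with $s(X)=0$ shows. Thus
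\[
\opt_{l+1}=2\opt_l-\beta+h_0,\qquad \psi^{l+1,s}=\phi_{h_0+s}\quad(s=0,\dots,n).
\]

Draw a fresh pair $(Y',u')$. The sketch of $L_\tau^*\psi^{l,s}$ at $(Y',u')$ is the sketch of $\psi^{l,s}$ at $(L_\tau Y'L_\tau,L_\tau u')$. This pair is random and independent of $(Y,u)$, so Theorem~\ref{T:resample} computes the sketch. We do this for all $s$ and for $3n+1$ fixed nonzero values of $\tau$. Since sketches are linear, interpolation in \eqref{eq:phase} gives the sketches of all $\phi_h$ at $(Y',u')$. It is likely that $h_0$ is the least $h$ with $(\phi_h)_{Y'}(1)\neq0$. This restores the invariant, and the sketches have not grown.

(4) \emph{Output.} After the last phase we know $\opt_\ell$, the minimum cost. For (a), run the algorithm with the costs $2^nw_e+2^{e-1}$. The binary digits of the minimum modulo $2^n$ then name an optimal set.

For (b), use the original costs. The wanted sum is $f(0)$, where $f(\tau):=\psi^{\ell,0}(e^{Z+\tau Y'})$ for a fresh random $Y'$. The polynomial $f$ has degree at most $n/2$. For each $\tau\neq0$ the matrix $Z+\tau Y'$ is random, so Theorem~\ref{T:resample} gives $f(\tau)$, and we interpolate.

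(5) \emph{Error and running time.} The functionals $\psi^{l,s}$ do not depend on the random choices. Hence a union bound shows that the total error probability is at most $\ell\operatorname{poly}(m,n)/|\K|$. The number of field operations is $\ell\operatorname{poly}(m,n)$. An extension field that makes the error small enough can be constructed in randomized polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $A$ is rational, clear denominators and reduce modulo a prime that exceeds Hadamard's bound on its minors. This does not change $\cF$. So we may work over a finite field that has distinct nonzero elements $y_0,\dots,y_R$.

All values $r(X)$ lie in an interval of $R+1$ integers. By solving a Vandermonde system we find $\alpha_0,\dots,\alpha_R$ such that, for every $k$ in this interval,
\begin{equation}\label{eq:filter}
\sum_j\alpha_jy_j^k=\begin{cases}1&\mbox{if }k\in c,\\0&\mbox{otherwise.}\end{cases}
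\end{equation}
Obtain $A_j$ from $A$ by multiplying the row and the column of each $e\in E$ by $y_j^{r_e}$. Then $\sum_j\alpha_j\Pf A_j[T\cup X]$ equals $\Pf A[T\cup X]$ if $r(X)\in c$, and $0$ otherwise. Theorem~\ref{T:sums}(a) applies.
\end{proof}

\subsection{Matchings, budgets, and counting}

\begin{proof}[Proof of Theorem~\ref{T:matching}]
Put $E=V\setminus T$, and choose $y_j,\alpha_j$ as in \eqref{eq:filter} over a large finite field. Let $A_j$ be the Tutte matrix of $G$ in which the edge $f$ contributes $z_fy_j^{r_f}$. Then
\[
\sum_j\alpha_j\Pf A_j[T\cup X]=\sum_M\pm\prod_{f\in M}z_f,
\]
where $M$ runs over the perfect matchings of $G[T\cup X]$ with $r(M)\in c$. This polynomial in $z$ is nonzero exactly when such a matching exists.

Substitute random values for $z$. An infeasible set $X$ never enters the support, and a fixed optimal set stays in it with high probability. Hence Theorem~\ref{T:sums}(a) returns an optimal $X$. To recover a matching, go through the edges of $G[T\cup X]$ and delete each edge whose removal leaves the polynomial nonzero, testing this at a fresh random point.
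\end{proof}

\begin{Corollary}\label{C:edge}
Let $G=(V,F)$, $r\in\Z^F$, and $c$ be given.
\begin{enumerate}
\item[(a)] For convex integer functions $f_v$ with values in binary, a randomized algorithm minimizes $\sum_vf_v(\deg_H(v))$ over all $H\subseteq F$ with $r(H)\in c$, in time polynomial in $R$ and the input length.
\item[(b)] Let $w\in\Z^F$ be binary edge costs, and let a set $Q\subseteq V$ be given that meets every edge $f$ with $|w_f|>W$. A randomized algorithm finds a cheapest perfect matching $M$ with $r(M)\in c$, in time polynomial in $2^{|Q|}$, $W$, $R$, and the input length.
\end{enumerate}
\end{Corollary}

\begin{proof}
(a) Replace each edge $e=uv$ by two adjacent vertices $e_u,e_v$, and let $T$ consist of all these vertices. Replace each old vertex $v$ by vertices $v_1,\dots,v_{\deg v}$. Join each $v_i$ to every $e_v$, and give it the cost $f_v(i)-f_v(i-1)$.

A matching that covers $T$ defines the set $H$ of those $e$ for which $e_ue_v$ is not used, and every $H$ arises in this way. The matching covers exactly $\deg_H(v)$ of the $v_i$. By convexity, the least cost for a given $H$ is $\sum_v(f_v(\deg_H(v))-f_v(0))$. Give $e_ue_v$ the multiplicity $r_e$ and all other edges multiplicity $0$. The matching then has total multiplicity $r(F)-r(H)$, and Theorem~\ref{T:matching} applies.

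(b) Replace each edge inside $Q$ by a path of three edges. The first keeps the cost and the multiplicity, and the other two get zero. So we may assume that $Q=\{v_1,\dots,v_p\}$ is stable. Split each $v_i$ into leaves, one for each incident edge, and move the cost of that edge to its leaf. Let $T$ be the set of all other vertices.

Label the edges that came from $v_i$ with $2^{i-1}$. A matching covering $T$ corresponds to a perfect matching of $G$ if and only if it uses exactly $p$ labelled edges and their labels sum to $2^p-1$. Indeed, a sum of $p$ powers of two with a repeated term has fewer than $p$ ones in binary.

Now merge four quantities into one multiplicity function: the number of labelled edges, the sum of the labels, $r$, and the total cost of the unlabelled edges. Apply Theorem~\ref{T:matching} once for each value of the last quantity, and keep the best result.
\end{proof}

In the next statement, the \emph{items} are the elements of $E$ in the setting of Theorem~\ref{T:main} and the edges in the setting of Theorem~\ref{T:matching}. A \emph{solution} is a member of $\cF$ or a matching covering $T$, respectively.

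\begin{Corollary}\label{C:budget}
In both settings, let nonnegative binary values $p_e$ on the items, a budget $B$, and $\varepsilon>0$ be given. Suppose that some solution has cost at most $B$. A randomized algorithm finds a solution of cost at most $B$ whose value is at least $1-\varepsilon$ times the maximum over such solutions, in time polynomial in $1/\varepsilon$ and the input length. The same holds for minimization, with the factor $1+\varepsilon$.
\end{Corollary}

\begin{proof}
Let $N$ be the number of items. For each $\pi\in\{0\}\cup\{p_e\}$, delete the items with $p_e>\pi$ and put $r_e=\lfloor Np_e/(\varepsilon\pi)\rfloor$, with $r=0$ if $\pi=0$. For each $k\le N^2/\varepsilon$, compute a cheapest solution of total multiplicity $k$. Return the best of these solutions that respects the budget.

Let $X^*$ be optimal. Consider the run in which $\pi$ is the largest value in $X^*$ (or $0$ if $X^*$ is empty) and $k=r(X^*)$. The solution $X$ found in this run costs no more than $X^*$. Since $r(X)=r(X^*)$, we have $|p(X)-p(X^*)|\le\varepsilon\pi\le\varepsilon p(X^*)$.
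\end{proof}

For graphic matroids, this is the constrained spanning tree problem from the introduction.

\begin{Corollary}\label{C:count}
Suppose that $A$ is an integer matrix with $\Pf A[T\cup X]\in\{0,\pm1\}$ for all $X\subseteq E$, as is the case for spanning trees. Then the exact number of optimal solutions in Theorem~\ref{T:main} can be computed by a randomized algorithm in time polynomial in $R$ and the input length.
\end{Corollary}

\begin{proof}
Make $|T|$ even as before, and work modulo a prime larger than $2^n$ and $R+1$. Let $A_j$, $\alpha_j$, and $\psi$ be as in the proof of Theorem~\ref{T:main}. Take disjoint copies $T',E'$ of $T,E$, with the same costs on $E'$ as on $E$. The matrices $A_i\oplus(-A_j)$ with coefficients $\alpha_i\alpha_j$ define the functional
\[
X_1\cup X_2'\ \mapsto\ (-1)^{(|T|+|X_2|)/2}\,\psi(X_1)\psi(X_2),
\]
where only even sets $X_1,X_2$ contribute. Its cheapest sets are those in which both $X_1$ and $X_2$ are optimal.

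Let $Z_{ee'}=-Z_{e'e}=1$ for $e\in E$, and let all other entries of $Z$ be zero. Then $\Pf Z[X_1\cup X_2']$ is $(-1)^{|X_1|/2}$ if $X_1=X_2$, and $0$ otherwise. So Theorem~\ref{T:sums}(b) returns $(-1)^{|T|/2}$ times the number of optimal solutions.
\end{proof}

\subsection{Separation problem}

Given a rational point $x^*$, we have to confirm that $x^*\in\POL$ or find a valid inequality that it violates. We use the following case of the theorem of Gr\"otschel, Lov\'asz, and Schrijver~\cite[Theorem 6.4.9]{GLS}: for a polytope with $0/1$ vertices, separation can be done in polynomial time with polynomially many calls to an exact linear optimization oracle. The objective functions in these calls have polynomially many bits, so a pseudo-polynomial algorithm cannot serve as the oracle. Theorem~\ref{T:main} can, once the error probability of each call is made small enough.

\begin{Corollary}
For every linear delta-matroid, a randomized algorithm solves the separation problem for $\POL$ in time polynomial in $R$ and the input length. \hfill$\Box$
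\end{Corollary}

\section{Concluding remarks}

For ordinary cardinality constraints, tractability comes from convexity. With unary multiplicities the convexity is lost, but on a linear delta-matroid the problem stays polynomial for an algebraic reason. Every face of $\POL$ has a signed generating function in $\cS_{R+1}$, however large the costs that expose it.

Our results have three limitations. First, they give no explicit list of inequalities of the kind found in \cite{MS}. Second, the algorithms are randomized, and the degree of their running time, which we have not tried to optimize, is far too large for practical use. We do not know how to avoid randomness even for spanning trees.

Third, we do not obtain a polynomial algorithm for the intersection of two linear matroids under such a constraint, or for exact perfect matching with binary costs on all edges. Corollary~\ref{C:edge}(b) is polynomial only when the expensive edges are covered by $O(\log|V|)$ vertices. The obstacle lies in Lemma~\ref{L:decode}, which replaces elements by random linear combinations of elements. A combination of vertices is again a vector, whereas a combination of edges is an alternating matrix of large rank, and Lemma~\ref{L:rank2} does not apply to it.

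\end{document}
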